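\documentclass[11pt,leqno]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\Z{\mathbb Z}
\def\cF{\mathcal F}
\def\inte{\mathrm{int}\,}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{question}[theorem]{Question}
\newtheorem*{conjecture*}{Conjecture}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{coro}[theo]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title{Analytic mechanical models of ergodic flows}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every aperiodic ergodic flow of a probability space is isomorphic to the flow of a real entire Hamiltonian of $\R^4$ on a regular energy level, endowed with its Liouville measure. This gives, for ergodic flows, the mechanical models conjectured by von Neumann (1932). We prove also that every aperiodic ergodic automorphism is isomorphic to an analytic diffeomorphism of $\R^3$ preserving an analytic density. The models are not compact, and in general they cannot be. The main tool is Berger's version of the approximation by conjugacy method, in which the conjugacies are entire automorphisms. We apply it to a translation instead of a rotation.
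\end{abstract}

\tableofcontents

\section{Statement of the main theorems}

Ergodic theory was created to study Hamiltonian flows on their energy levels, and was then developed for flows on abstract probability spaces. A basic question is whether this abstraction has produced any new system. Von Neumann \cite{vN32} suggested that it has not. We are going to confirm this in the ergodic case. Two degrees of freedom suffice, and the Hamiltonian can be taken entire; see Theorem \ref{mainA}. We will prove also a counterpart in discrete time; see Theorem \ref{mainC}.

The proof builds on the way Berger \cite{Ber22} made the Anosov--Katok method \cite{AK70} work for analytic maps of the cylinder. We combine it with a cutting and stacking argument.

\subsection{Mechanical models of flows}

A \emph{flow} is a jointly measurable, measure-preserving action $(T^t)_{t\in\R}$ on a standard probability space $(X,\mu)$. It is \emph{aperiodic} if its periodic points form a null set. Two flows are \emph{isomorphic} if there is an isomorphism of the measure spaces which, for every $t$, conjugates their time-$t$ maps almost everywhere.

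We denote the points of $\R^4$ by $(z,q,p)$, with $z=(x,y)$, and we use the symplectic form $dx\wedge dy+dq\wedge dp$. A function is \emph{real entire} if it is holomorphic on $\C^4$ and real on $\R^4$. If $0$ is a regular value of $H:\R^4\to\R$, the \emph{Liouville measure} $m_H$ is the Riemannian volume of the hypersurface $\{H=0\}$ divided by $|\nabla H|$.

\begin{conjecture*}[von Neumann {\cite[p.~590]{vN32}}]
Every flow is isomorphic to a continuous flow, perhaps even to a continuously differentiable one, or even to a mechanical one.
\end{conjecture*}

We understand a mechanical flow to be a Hamiltonian flow on an energy level, with the Liouville measure. Continuous models were obtained by Ambrose--Kakutani \cite{AK42}. Arnoux--Ornstein--Weiss \cite{AOW85} proved that every ergodic flow is isomorphic to a $C^\infty$ flow on some open surface, built from an exchange of infinitely many intervals. Their theorem is the closest to ours. It does not give mechanical models, since an energy level has odd dimension.

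Particular Hamiltonian flows with unexpected ergodic properties were constructed by Katok \cite{Kat73}, using the approximation by conjugacy method. This method now has analytic versions on several manifolds; see \cite{BK19,Ber22,Ber24,Del26}. These works rely on very fast periodic approximations, which forbid mixing, and so they cannot reach an arbitrary isomorphism class. To our knowledge the last part of the conjecture has remained open, even for smooth Hamiltonians of $\R^{2d}$.

\begin{theo}\label{mainA}
For every aperiodic ergodic flow $T$, there is a real entire function $H$ such that:
\begin{enumerate}
\item $0$ is a regular value of $H|\R^4$, and $m_H$ is a probability measure;
\item the Hamiltonian flow of $H$ on $\{H=0\}\cap\R^4$ is complete and, endowed with $m_H$, it is isomorphic to $T$.
\end{enumerate}
\end{theo}

The only other ergodic flows consist of a fixed point or of a single periodic orbit.

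\begin{remark}\label{sharp}
Theorem \ref{mainA} cannot be improved in any of the following ways.
\begin{enumerate}
\item One degree of freedom does not suffice, since a regular level is then a curve.
\item The level cannot be required to be compact. Indeed, the entropy would be finite by Kushnirenko's theorem \cite{Kus65}.
\item The Hamiltonian cannot be required to be a kinetic energy plus a potential. Indeed, reversing the momenta would conjugate the flow to its inverse. The suspension of Anzai's automorphism \cite{Anz51} admits no such conjugacy.
\end{enumerate}
\end{remark}

Applying the theorem to Bernoulli flows, and to translation flows of compact abelian groups, gives at once:

\begin{coro}\label{coroB}
The flow of a real entire Hamiltonian of $\R^4$ on a regular level of finite measure can be Bernoulli with any entropy in $(0,\infty]$. It can also be ergodic with pure point spectrum equal to any prescribed countable dense subgroup of $\R$.
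\end{coro}

\subsection{Analytic models of automorphisms}

In discrete time, von Neumann's question is known as the smooth realization problem. It is usually asked on compact manifolds, for automorphisms of finite entropy; see \cite{FK04,FW22}. We do not address the compact problem. Lind--Thouvenot \cite{LT77} realized the ergodic automorphisms of finite entropy by area-preserving homeomorphisms of the torus, and the interval exchanges of \cite{AOW85} are discontinuous. We do not know of an earlier realization of a general ergodic automorphism by a diffeomorphism with a smooth invariant measure, even on an open manifold.

\begin{theo}\label{mainC}
Every aperiodic ergodic automorphism of a standard probability space is isomorphic to a real analytic diffeomorphism of $\R^3$, endowed with an invariant probability measure with positive real analytic density.
\end{theo}

This diffeomorphism is not claimed to be entire. Our construction winds a box along a helix, and so it needs three dimensions. This leaves open:

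\begin{question}
Does Theorem \ref{mainC} hold with $\R^2$ instead of $\R^3$?
\end{question}

\subsection{Sketch of proof and approximation theorem}\label{sketch}

In the analytic category, the difficulty of the approximation by conjugacy method is that the complex singularities of the conjugacies may approach the real domain. The solution found in \cite{Ber22} has two parts. The conjugacies are compositions of entire twist maps, so they have no singularity at all. Compact supports are replaced by smallness on large compact subsets of the complex domain. We shall use both parts.

An \emph{entire symplectomorphism} is a holomorphic automorphism of $\C^4$ which preserves $\R^4$ and the symplectic form. The Hamiltonian of Theorem \ref{mainA} will be a limit of functions
\[H_j=(p\circ\Phi_j)\cdot\exp(-u_j),\]
where $\Phi_j$ is an entire symplectomorphism and $u_j$ is real entire. The flow of $p$ is the translation along the $q$-axis. Hence the flow of $H_j$ on its zero level is a reparametrized translation. We match a large flow box of this level with a Rokhlin tower of $T$.

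A much higher tower of $T$ prescribes the order in which the orbit segments of the box must be visited, and the waiting times between visits. To get the order, we first apply a map $k$ in the variable $z$. This leaves the function $p$ unchanged, and we can arrange that the prescribed return map becomes nearly $z\mapsto z+(1,0)$. Then we perturb $p$ so that its orbits become helices with this return map. The perturbation is chosen after $k$, so it can be as small as we like. The price is a very long return time. We correct it by modifying $u_j$ away from the box.

We now state these three approximations. A \emph{polynomial twist} is a map $(x,y)\mapsto(x+f(y),y)$ or $(x,y)\mapsto(x,y+f(x))$, with $f$ a real polynomial. The first statement is close to the block-slide technique of \cite{BK19}.

\begin{proposition}\label{twists}
Let $D\subset\R^2$ be a bounded Borel set and let $\beta:D\to\R^2$ be a bounded, area-preserving Borel injection. There are compositions $k_n$ of polynomial twists such that $k_n\to\beta$ in measure on $D$.
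\end{proposition}

For $R>0$ and $y<\pi R^2$, put
\begin{equation}\label{defW}
\begin{aligned}
g_R(x,y)&=\sqrt{R^2-y/\pi}\cdot(-\sin2\pi x,\cos2\pi x),\\
W_R(x,y,q)&=(g_R(x,y),\,q+2\pi Rx).
\end{aligned}
\end{equation}
The map $g_R$ preserves the area form. Two points have the same image by $g_R$ if and only if their difference is in $\Z\times\{0\}$. Thus $W_R$ preserves the volume form, and it is injective on $\{|q|<\pi R\}$. It stacks on one vertical line the vertical segments over $z$, $z+(1,0)$, and so on. Wrapping maps of this kind are classical in symplectic topology; see \cite{LM95}.

\begin{theorem}[Approximation of the wrapping]\label{wrap}
There are entire symplectomorphisms $\Theta_R$ such that, when $R\to\infty$:
\begin{enumerate}[(a)]
\item $p\circ\Theta_R\to p$ uniformly on the compact subsets of $\C^4$;
\item $\Gamma_R(z,q):=\Theta_R^{-1}(W_R(z,q),0)$ tends to $(z,q,0)$ uniformly on the compact subsets of $\R^3$;
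\item if $K\subset\R^4$ is compact, $U\subset\R^3$ is open and bounded, and $K\cap\{p=0\}\subset U\times\{0\}$, then $K\cap\{p\circ\Theta_R=0\}\subset\Gamma_R(U)$ for $R$ large.
\end{enumerate}
\end{theorem}

The last statement plays the role that Runge's theorem has in \cite{Ber22}. It is a classical fact of Whitney--Carleman type; see \cite{DHKW26} for recent versions for diffeomorphisms. For a compact set $K\subset\R^4$, put
\[\hat K=\{\zeta\in\C^4:\ \mathrm{Re}\,\zeta\in K,\ |\mathrm{Im}\,\zeta|\le \mathrm{dist}(\mathrm{Re}\,\zeta,\R^4\setminus K)\}.\]
When $K$ exhausts $\R^4$, the compact set $\hat K$ exhausts $\C^4$.

\begin{proposition}\label{gauss}
Let $v:\R^4\to\R$ be continuous, with compact support disjoint from the compact set $K$. There are real entire functions which converge to $v$ uniformly on $\R^4$, and to $0$ uniformly on a complex neighborhood of $\hat K$.
\end{proposition}

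These three results are proved in Section \ref{secapprox}.

\section{Proof of the main theorems}

\subsection{Notations for towers and joinings}

Let $T$ be an aperiodic ergodic flow or automorphism of $(X,\mu)$. Times are real in the first case and integer in the second. Time intervals carry the Lebesgue measure or the counting measure accordingly. By \cite{Var63}, we can assume that $X$ is a compact metric space on which $T$ acts continuously.

In measurable constructions, sets and maps are Borel, and null sets are neglected. The measure of a set $G$ is denoted by $|G|$.

Let $G$ be a non-atomic standard measure space of finite mass. A \emph{tower} of height $L$ over $G$ is a map $\iota:G\to X$ such that $(z,t)\mapsto T^t\iota(z)$ is a measure-preserving injection of $G\times[0,L)$ into $X$. The Rokhlin lemma states that such a tower exists whenever $L|G|<1$; see \cite{Lin75} for flows.

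Let $D$ be a non-atomic standard measure space of finite mass, and let $r$ be a bounded function from $D$ to the positive times. For $0<\delta\le1/10$, a \emph{$\delta$-marking} of $(D,r)$ is a tower $\iota$ of height $L$ over a subset $G\subset D$ such that
\begin{equation}\label{marking}
\sup_Gr<L,\qquad \int_Dr<1-\delta,\qquad |G|\inf_Gr\ge1-\delta-\delta^2,\qquad |G|\le\delta^2 .
\end{equation}
In the applications, $r(z)$ is the time needed to cross a box above the point $z$. The unmarked part of the box has mass at most $\delta^2$, which is much less than the mass $\delta$ still available. This will allow us to fit the whole box in a higher tower.

\begin{lemma}[Stacking]\label{stack}
Let $(D,r)$ be $\delta$-marked and put $\eta=\delta^3/4$. For an integer $M$, put
\[a=|D|/M\qquad\text{and}\qquad L'=\lfloor(1-\delta^2)/a\rfloor.\]
If $M$ is large enough, there are a tower $\iota'$ of height $L'$ over a space $A$ of mass $a$, an integer $m\le M$, maps $z_i:A\to D$ and time functions $t_i$ on $A$, for $1\le i\le M$, such that:
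\begin{enumerate}[$(S_1)$]
\item the $z_i$ are measure-preserving injections whose images partition $D$;
\item $t_1\ge\eta L'$, \ $t_{i+1}\ge t_i+r\circ z_i$ for $i<M$, and $t_M+r\circ z_M\le(1-\eta)L'$;
\item for $i\le m$ and $b\in A$, we have $z_i(b)\in G$ and $\iota(z_i(b))=T^{t_i(b)}\iota'(b)$;
\item $m\,a\inf_Gr>1-3\delta$.
\end{enumerate}
\end{lemma}

The isomorphisms will be obtained as limits of joinings, following an idea of Burton--Rothstein \cite{BR77}. Put $\delta_0=1/10$ and $\delta_{j+1}=\delta_j^2$.

Let $Y$ be a manifold which is the increasing union of open subsets $Y_j$. A \emph{test function for $Y_j$} is a continuous function $Y\times X\to[0,1]$ which, outside $C\times X$ for some compact $C\subset Y_j$, depends only on the $X$-coordinate. Note that such a function is determined by its restriction to $Y_j\times X$.

\begin{lemma}[Limit]\label{limit}
Let $\lambda_j$ be measures on $Y_j\times X$ of mass greater than $1-4\delta_j$. Assume that each $\lambda_j$ is carried by the graph of an injection from a subset of $Y_j$ to $X$, and that its second marginal is at most $\mu$. One can choose finite sets $\cF_j$ of test functions for $Y_j$, with $\cF_j$ depending only on $(Y_i,\lambda_i)_{i\le j}$, such that the following holds. If
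\[|\lambda_{j+1}(f)-\lambda_j(f)|\le5\delta_j\qquad\text{for all $j$ and all }f\in\cF_j,\]
then $\lambda_j$ converges weakly to a probability measure $\lambda_\infty$ with second marginal $\mu$. Moreover $\lambda_\infty$ is carried by the graph of an isomorphism between its two marginals.
\end{lemma}

Both lemmas are proved in Section \ref{secmeas}. We will also use:

\begin{fact}\label{inmeasure}
Let $D\subset\R^d$ have finite measure. Let $h_n,h:D\to\R^d$ be measure-preserving injections such that $h_n\to h$ in measure. Then $\phi\circ h_n\to\phi\circ h$ in measure, for every Borel map $\phi$ from $\R^d$ to a separable metric space. Moreover $|h_n(D)\triangle h(D)|\to0$, and $h_n^{-1}\to h^{-1}$ in measure on $h(D)$.
\end{fact}

\begin{proof}
By Lusin's theorem, $\phi$ is continuous on a closed set whose complement has small measure. The maps $h_n$ and $h$ take their values in this set, except on subsets of $D$ of equally small measure. This gives the first assertion. The others follow by applying it to the indicator function of $h(D)$ and to an extension of $h^{-1}$.
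\end{proof}

\subsection{Proof of Theorem \ref{mainA} on mechanical models}

A \emph{model} is a triple $(\Phi,u,B)$, where $\Phi$ is an entire symplectomorphism, $u$ is a real entire function, and $B=D\times[-N,N]$ for a closed disk $D\subset\R^2$. We associate to it:
\begin{gather*}
H=(p\circ\Phi)\exp(-u),\qquad \Sigma=\{H=0\}\cap\R^4,\qquad \psi(z,q)=\Phi^{-1}(z,q,0),\\
\rho=\exp(u\circ\psi),\qquad c(z,q)=\int_{-N}^q\rho(z,s)\,ds,\qquad r(z)=c(z,N).
\end{gather*}
The level $\Sigma$ is regular, and $\psi$ is a proper embedding of $\R^3$ with image $\Sigma$. In the chart $\psi$, the Liouville measure is $\rho\,dz\,dq$ and the Hamiltonian vector field is $\rho^{-1}\partial_q$. Hence $c$ is the time elapsed since the bottom of $B$.

The model is \emph{$\delta$-marked} if a $\delta$-marking $\iota$ of $(D,r)$ is given. We then define a measure $\lambda$ on $\R^4\times X$ by
\begin{equation}\label{deflambda}
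\lambda(f)=\int_G\int_{-N}^Nf\big(\psi(z,q),\,T^{c(z,q)}\iota(z)\big)\,\rho(z,q)\,dq\,dz .
\end{equation}
In the coordinates $(z,c)$, this is the Lebesgue measure on $\{z\in G,\ 0\le c\le r(z)\}$. So by \eqref{marking}, it is carried by the graph of an injection, its second marginal is at most $\mu$, and its mass is at least $1-\delta-\delta^2$. Objects attached to a second model are denoted with a prime. We prove below:

\begin{claim}\label{claimA}
Let $(\Phi,u,B)$ be a $\delta$-marked model. Let $K\subset K^+$ be compact subsets of $\R^4$ with $\Sigma\cap K\subset\psi(\inte B)$. Let $\epsilon,\tau>0$, and let $\cF$ be a finite set of continuous functions $\R^4\times X\to[0,1]$. Then there is a $\delta^2$-marked model $(\Phi',u',B')$ such that:
\begin{enumerate}[$(P_1)$]
\item $\|H'-H\|_{C^2(\hat K)}<\epsilon$;
\item $\Sigma'\cap K^+\subset\psi'(\inte B')$;
\item the $H'$-orbit of every point of $\Sigma'\cap K$ is defined, and stays in $\psi'(\inte B')$, during the time interval $[-\tau,\tau]$;
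\item $|\lambda'(f)-\lambda(f)|\le5\delta$ for every $f\in\cF$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof that Claim \ref{claimA} implies Theorem \ref{mainA}]
We construct $\delta_j$-marked models, numbers $\epsilon_j>0$, and compact sets $K_j$ with $\Sigma_j\cap K_j\subset\psi_j(\inte B_j)$.

We start with $\Phi_0=id$, $u_0=0$, $L=200$, $2N=L-1/2$, and a disk $D=G$ of area $(1-\delta_0)/L$. The Rokhlin lemma provides a $\delta_0$-marking. We put $K_0=\emptyset$ and $\epsilon_0=1$.

Given step $j$, we apply the claim with $K=K_j$, $\epsilon=\epsilon_j$ and $\tau=j+1$. For $K^+$ we take the union of $K_j$ and the closed ball of radius $j+1$. For $\cF$ we take the set $\cF_j$ of Lemma \ref{limit}, with $Y_j=Y=\R^4$.

The union of $K^+$ and of the orbit segments in $(P_3)$ is compact. It is disjoint from the closed set $\Sigma_{j+1}\setminus\psi_{j+1}(\inte B_{j+1})$. Let $K_{j+1}$ be a compact neighborhood of this union which is still disjoint from that closed set. By compactness and continuous dependence of the orbits, we can choose $\epsilon_{j+1}\le\epsilon_j/2$ such that every smooth function $\tilde H$ which is $2\epsilon_{j+1}$-close to $H_{j+1}$ in $C^2(K_{j+1})$ satisfies:
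\begin{itemize}
\item $d\tilde H$ does not vanish on $\{\tilde H=0\}\cap K_{j+1}$;
\item the $\tilde H$-orbit of every point of $\{\tilde H=0\}\cap K_j$ is defined on $[-j-1,j+1]$.
\end{itemize}
This completes the induction.

By $(P_1)$, the sequence $H_j$ converges locally uniformly on $\C^4$ to a real entire function $H$, which is $2\epsilon_j$-close to $H_j$ in $C^2(K_j)$. Thus $\Sigma=\{H=0\}\cap\R^4$ is a regular level, on which the flow $\varphi^t$ of $H$ is complete.

By $(P_4)$ and Lemma \ref{limit}, the measures $\lambda_j$ converge weakly to a probability measure $\lambda_\infty$. It is carried by the graph of an isomorphism from its first marginal $\nu$ to $\mu$.

Let us show that $\nu=m_H$. On $K_j$, the first marginal of $\lambda_j$ differs from $m_{H_j}$ by a measure of mass at most $\delta_j^2$, by \eqref{marking}. Near a point of $\Sigma$, the levels $\Sigma_j$ are graphs which converge in the $C^1$ topology. A point outside $\Sigma$ has a neighborhood which misses $\Sigma_j$ for $j$ large. Hence $m_{H_j}(f)\to m_H(f)$ for every continuous function $f$ with compact support. So $\nu=m_H$, and $m_H$ is a probability measure.

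It remains to show that $\lambda_\infty$ is invariant by $\varphi^t\times T^t$, since this means that the isomorphism conjugates $\varphi^t$ to $T^t$. Fix $t$, and let $\varphi_j^t$ be the local flow of $H_j$. In the coordinates $(z,c)$, the map $\varphi^t_j\times T^t$ is the translation $c\mapsto c+t$. So it preserves $\lambda_j$, up to parts of mass at most $|t|\,|G_j|\le|t|\delta_j^2$.

The map $\varphi^t$ is defined on an open set $\Omega\supset\Sigma$, and $\varphi_j^t\to\varphi^t$ uniformly on the compact subsets of $\Omega$. As $\lambda_\infty(\Omega\times X)=1$, for every $\alpha>0$ there is a compact $C\subset\Omega$ such that $\lambda_j(C\times X)>1-\alpha$ for $j$ large. We can thus pass to the limit, and we obtain $\lambda_\infty(f\circ(\varphi^t\times T^t))=\lambda_\infty(f)$ for every continuous $f$ with compact support.
\end{proof}

\begin{proof}[Proof of Claim \ref{claimA}]
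We construct a sequence of models indexed by $n$, and we show that they are suitable for $n$ large. The index $n$ is mostly omitted, and $o(1)$ refers to $n\to\infty$.

\medskip\noindent\emph{Step 1: the stacking.}
For a small constant $\alpha\in(0,1)$, the tower $\iota$ is also a $\delta$-marking of $(D,r+\alpha)$. We apply Lemma \ref{stack} to $(D,r+\alpha)$, with $M$ so large that $3a\le\delta^4$ and $\eta L'\ge\tau+2$. By $(S_2)$ we have the strict inequalities
\begin{equation}\label{gaps}
t_1>\tau+1,\qquad t_{i+1}>t_i+r\circ z_i,\qquad t_M+r\circ z_M<L'-\tfrac12-(\tau+1).
\end{equation}
As $ma\le|G|\le\delta^2$, Property $(S_4)$ gives
\begin{equation}\label{matched}
m\,a\inf_Gr>1-4\delta .
\end{equation}

We identify the measure space $A$ with the rectangle $[0,1)\times[0,a)$, and we put $\Pi=[0,M)\times[0,a)$. By $(S_1)$, the formula
\[\beta(z_i(b))=b+(i-1,0)\]
defines an area-preserving bijection $\beta:D\to\Pi$. Let $k=k_n\to\beta$ be given by Proposition \ref{twists}. The objects $M$, $a$, $L'$, $z_i$, $t_i$ and $\iota'$ do not depend on $n$.

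\medskip\noindent\emph{Step 2: the conjugacy.}
Fix a compact neighborhood $\tilde K$ of $K$ such that $\Sigma\cap\tilde K\subset\psi(\inte B)$. Given $n$, we take $R$ large, with $\pi R>N$ and $k(D)\cup\Pi\subset\{y<\pi R^2\}$. We put $g=g_R$ and
\[\Phi'=\Theta_R\circ(k\times id)\circ\Phi,\qquad E:(z,q)\in B\mapsto W_R(k(z),q).\]
The map $\Phi'$ is an entire symplectomorphism. It determines $\Sigma'$ and $\psi'$. The map $E$ is a volume-preserving embedding, and
\[\psi'\circ E(z,q)=\Phi^{-1}\circ(k\times id)^{-1}\circ\Gamma_R(k(z),q).\]

Note that $p\circ(k\times id)=p$. We apply Theorem \ref{wrap}, using in (c) the compact set $(k\times id)\circ\Phi(\tilde K)$ and the interior $U$ of $k(D)\times[-N,N]$. It allows us to fix $R=R_n$ such that
\begin{gather}
\|(p\circ\Phi'-p\circ\Phi)\exp(-u)\|_{C^2(\hat K)}<\epsilon/2,\label{R1}\\
|\psi'\circ E-\psi|<1/n\quad\text{on }B,\label{R2}\\
\Sigma'\cap\tilde K\subset\psi'(E(B)).\label{R3}
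\end{gather}
Then we take $B'=D'\times[-N',N']$ so large that $(P_2)$ holds and that $E(B)\subset\inte D'\times(1-N',N'-1)$.

\medskip\noindent\emph{Step 3: the regular columns.}
Put $\hat\rho=\exp(u\circ\psi'\circ E)$ on $B$, and $\hat r(z)=\int_{-N}^N\hat\rho(z,q)\,dq$. By \eqref{R2}, we have $\hat\rho\to\rho$ and $\hat r\to r$ uniformly. For $b\in A$ and $i\in\Z$, put
\[\hat z_i(b)=k^{-1}(b+(i-1,0)).\]
By \eqref{defW}, the \emph{column} $\{g(b)\}\times\R$ meets $E(B)$ exactly along the segments $E(\{\hat z_i(b)\}\times[-N,N])$, for the $i$ such that $\hat z_i(b)\in D$. We call these segments the \emph{blocks} of the column. They are disjoint, and they are placed in the order of increasing $i$.

We say that $b$ and its column are \emph{regular} if the following two conditions hold:
\begin{itemize}
\item $\hat z_i(b)\in D$ if and only if $1\le i\le M$;
\item the inequalities \eqref{gaps} hold at $b$ with $\hat r\circ\hat z_i$ instead of $r\circ z_i$.
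\end{itemize}
By Fact \ref{inmeasure}, $|k(D)\triangle\Pi|\to0$ and $\hat z_i\to z_i$ in measure for $1\le i\le M$. As $r$ is continuous and the inequalities \eqref{gaps} are strict, the set $A_{reg}$ of regular points has area $a-o(1)$.

The compact set $V=g(k(D))$ is the projection of $E(B)$ to $D'$. It is included in $g(A)\cup g(k(D)\setminus\Pi)$. Therefore
\begin{equation}\label{shadow}
|V\setminus g(A_{reg})|=o(1).
\end{equation}

\medskip\noindent\emph{Step 4: the time change.}
Let $P=V\times\{N'-1\le|q|\le N'\}$. We first define a Borel function $\rho^\flat\ge0$ on $B'$, which is the density we would like to have:
\begin{itemize}
\item on $E(B)$, it is equal to $\exp(u\circ\psi')$;
\item on $P$, it is equal to $\tau+1$;
\item on the column of a regular $b$, it is constant on each of the $M+1$ remaining intervals. The constants are such that its integral from $-N'$ to the bottom of the $i$-th block is $t_i(b)$, and its integral from $-N'$ to $N'$ is $L'-1/2$;
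\item elsewhere, it is equal to $0$.
\end{itemize}
The constants in the third item are positive, by the definition of a regular point.

The part of $E(B)$ outside the regular columns has volume $2N(|D|-M|A_{reg}|)=o(1)$, and $\hat\rho$ is bounded independently of $n$. With \eqref{shadow}, this gives
\begin{equation}\label{massflat}
\int_{B'}\rho^\flat\le a(L'-\tfrac12)+o(1).
\end{equation}

The restriction of $\rho^\flat$ to the compact set $C=E(B)\cup P$ is continuous and positive. So there is a continuous positive function $\rho^*$ on $B'$ which is equal to $\rho^\flat$ on $C$ and satisfies $\|\rho^*-\rho^\flat\|_{L^1}<n^{-2}$. Indeed, it suffices to glue a positive continuous extension of $\rho^\flat|C$, on a small neighborhood of $C$, to a positive continuous $L^1$-approximation of $\rho^\flat$.

The function $\log\rho^*\circ\psi'^{-1}-u$ is continuous on $\psi'(B')$ and vanishes on $\psi'(E(B))$. By \eqref{R3} and Tietze's theorem, it has a continuous extension $v$ to $\R^4$, with compact support, which vanishes on $\tilde K$. Let $\tilde v$ be an approximation of $v$ given by Proposition \ref{gauss}, and put $u'=u+\tilde v$. If the approximation is good enough, then $(P_1)$ follows from \eqref{R1} and the Cauchy inequalities. Moreover $\rho'=\exp(u'\circ\psi')$ satisfies
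\begin{equation}\label{rhoprime}
|\rho'-\rho^\flat|<1/n\ \text{ on }C\qquad\text{and}\qquad\|\rho'-\rho^\flat\|_{L^1(B')}<n^{-2}.
\end{equation}

\medskip\noindent\emph{Step 5: the new marking and Property $(P_3)$.}
Let $A'$ be the set of regular $b$ such that $\int_{-N'}^{N'}|\rho'-\rho^\flat|(g(b),q)\,dq<1/n$. By \eqref{rhoprime} and Markov's inequality, $|A'|=a-o(1)$. Put $G'=g(A')$. The map $g(b)\mapsto\iota'(b)$ is a tower of height $L'$ over $G'$.

Let us check that it is a $\delta^2$-marking for $n$ large. On $G'$ we have $|r'-(L'-1/2)|<1/n$, and so $\sup_{G'}r'<L'$. By \eqref{massflat} and \eqref{rhoprime}, $\int_{D'}r'<aL'\le1-\delta^2$. Also $|G'|\le a\le\delta^4$, and
\[|G'|\inf_{G'}r'\ge a(L'-1)-o(1)\ge1-\delta^2-2a-o(1)\ge1-\delta^2-\delta^4 .\]

By \eqref{R3}, in the chart $\psi'$ a point of $\Sigma'\cap K$ belongs to $E(B)$. Its orbit is vertical, above a point of $V\subset\inte D'$. To leave $\inte B'$, in the future or in the past, this orbit must cross $P$. By \eqref{rhoprime}, this takes a time greater than $\tau$. This proves $(P_3)$.

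\medskip\noindent\emph{Step 6: Property $(P_4)$.}
Let $\lambda^\circ\le\lambda$ be obtained by restricting the integral \eqref{deflambda} to $z\in\bigcup_{i\le m}z_i(A)$. By $(S_1)$ and $(S_3)$,
\[\lambda^\circ(f)=\sum_{i\le m}\int_A\int_{-N}^Nf\big(\psi(z_i,q),\,T^{t_i+c(z_i,q)}\iota'(b)\big)\,\rho(z_i,q)\,dq\,db ,\]
where $z_i$ and $t_i$ are evaluated at $b$. Let $\lambda'^\circ\le\lambda'$ be the part of $\lambda'$ which corresponds to the first $m$ blocks of the columns over $G'$:
\[\lambda'^\circ(f)=\sum_{i\le m}\int_{A'}\int_{-N}^Nf\big(\psi'\circ E(\hat z_i,q),\,T^{c'\circ E(\hat z_i,q)}\iota'(b)\big)\,\rho'\circ E(\hat z_i,q)\,dq\,db .\]
For $b\in A'$, the definitions of $\rho^\flat$ and $A'$ give
\[\Big|c'\circ E(\hat z_i,q)-t_i-\int_{-N}^q\hat\rho(\hat z_i,s)\,ds\Big|<1/n .\]
We know that $\hat z_i\to z_i$ in measure. We know also that $\psi'\circ E\to\psi$, $\hat\rho\to\rho$ and $\rho'\circ E\to\rho$ uniformly on $B$. As $T$ is continuous, dominated convergence gives $\lambda'^\circ(f)\to\lambda^\circ(f)$ for every bounded continuous $f$.

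By \eqref{matched}, the mass of $\lambda^\circ$ is greater than $1-4\delta$, and so is the mass of $\lambda'^\circ$ for $n$ large. Hence $\lambda-\lambda^\circ$ and $\lambda'-\lambda'^\circ$ are positive measures of mass less than $4\delta$. For $f\in\cF$ we obtain $|\lambda'(f)-\lambda(f)|\le4\delta+o(1)$, which gives $(P_4)$.
\end{proof}

\subsection{Proof of Theorem \ref{mainC} on automorphisms}

In discrete time, no time change is available. The waiting times must be built into the wrapping, and the new box must be barely larger than the old one. We obtain the phase space as a direct limit of such boxes.

Let $S(x,y,q)=(x,y,q+1)$. A \emph{$\delta$-marked box} is a set $Q=\Delta\times[0,N]$, with $\Delta$ a closed square and $N$ a positive integer, together with a $\delta$-marking $\iota$ of
\[D=\Delta\times[0,1),\qquad r\equiv N+3 .\]
We put $\Lambda(S^lw)=T^l\iota(w)$ for $w\in G$ and $0\le l<N$. This is a measure-preserving injection of a subset of $Q$ into $X$. Let $\lambda$ be the image of the Lebesgue measure on this subset by $(id,\Lambda)$. By \eqref{marking}, its mass is $N|G|\ge1-\delta-4\delta^2>1-4\delta$.

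\begin{claim}\label{claimC}
Let $Q$ be a $\delta$-marked box and let $\cF$ be a finite set of test functions for $\inte Q$. There are a $\delta^2$-marked box $Q'=\Delta'\times[0,N']$ and a volume-preserving analytic local diffeomorphism $E$, from a neighborhood of $\Delta\times\R$ to $\R^3$, such that:
\begin{enumerate}[$(P_1)$]
\item $E$ commutes with $S$ and is injective on $Q$;
\item $E(Q)\subset\inte\Delta'\times(1,N'-1)$;
\item when $Q$ is identified with $E(Q)$, we have $|\lambda'(f)-\lambda(f)|\le5\delta$ for $f\in\cF$.
\end{enumerate}
\end{claim}

\begin{proof}[Proof that Claim \ref{claimC} implies Theorem \ref{mainC}]
We start with $L=200$, $N=L-4$, $|\Delta|=(1-\delta_0)/L$ and $G=D$. Applying the claim repeatedly, with the sets $\cF_j$ of Lemma \ref{limit}, we obtain boxes $Q_j$ and embeddings $E_j:Q_j\to Q_{j+1}$.

Let $Y$ be the direct limit of the sets $Y_j=\inte Q_j$. It is an analytic manifold with a positive analytic density $\nu$, whose mass is at most $1$. Being an increasing union of open $3$-cells, it is homeomorphic to $\R^3$ \cite{Bro61}. Hence it is diffeomorphic to $\R^3$ \cite{Mun60}, and so analytically diffeomorphic to it \cite{Gra58}.

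By $(P_2)$, the maps $S^{\pm1}$ send $E_j(Q_j)$ into $Y_{j+1}$. By $(P_1)$, these maps are compatible for different $j$. So they define an analytic diffeomorphism $F$ of $Y$ which preserves $\nu$.

By Lemma \ref{limit}, the measures $\lambda_j$ converge to a probability measure $\lambda_\infty$ carried by the graph of an isomorphism. Its first marginal is at most $\nu$, and so is equal to $\nu$. Finally $(F\times T)_*\lambda_j-\lambda_j$ has total variation at most $2|G_j|\to0$. Thus $\lambda_\infty$ is invariant by $F\times T$, and the isomorphism conjugates $F$ to $T$.
\end{proof}

\begin{proof}[Proof of Claim \ref{claimC}]
We apply Lemma \ref{stack} with $M$ so large that $3a\le\delta^4$ and $\eta L'>N+10$. The integer vector $(t_1,\dots,t_M)$ takes finitely many values. So we can identify $A$ with $[0,1)\times[0,a)\times[0,1)$ in such a way that the $t_i$ depend only on the second coordinate $y$. Put $\Pi=[0,M)\times[0,a)$. We define $\beta:D\to\Pi\times[0,1)$ by $\beta(z_i(b))=b+(i-1,0,0)$, and we extend it to $\Delta\times\R$ so that it commutes with $S$.

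\medskip\noindent\emph{The new box.}
Let $N'=L'-4$. Let $\Delta'$ be a square centered at $0$ with $a<|\Delta'|<aL'/(L'-1)$. When $l$ is large, a sublevel set of $x^{2l}+y^{2l}$ fills nearly all of $\Delta'$. The action-angle coordinates of this function then give, for some $\alpha>0$, an area-preserving analytic embedding
\[g:\R/\Z\times(-\alpha,a+\alpha)\to\inte\Delta'.\]
Put $G'=(g\times id)(A)$, with the tower $(g\times id)(b)\mapsto\iota'(b)$. We have $r'=L'-1$, $|\Delta'|r'<aL'\le1-\delta^2$, $|G'|=a$ and $|G'|r'\ge1-\delta^2-2a$. So this is a $\delta^2$-marking.

\medskip\noindent\emph{The rearrangement.}
Every measure-preserving bijection of a box of $\R^3$ is a limit in measure of smooth volume-preserving diffeomorphisms supported in its interior \cite{AK70,BG03}. We apply this in $\Pi\times[0,1)$, after sending $\Delta$ onto $\overline\Pi$ by an affine map. We extend the diffeomorphisms so that they commute with $S$.

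Each such diffeomorphism $h$ is a locally uniform limit of analytic volume-preserving diffeomorphisms commuting with $S$. Indeed, convolving $h-id$ with a Gaussian gives an analytic diffeomorphism $\tilde h$ commuting with $S$, whose Jacobian $J$ is uniformly close to $1$. It remains to compose $\tilde h$ on the right with the inverse of
\[(x,y,q)\mapsto\Big(\int_0^xJ(s,y,q)\,ds,\ y,\ q\Big).\]
We obtain analytic volume-preserving diffeomorphisms $k_n$ commuting with $S$, such that $k_n\to\beta$ in measure on $Q$, and such that $k_n(Q)$ is in the $1/n$-neighborhood of $\Pi\times[0,N]$.

\medskip\noindent\emph{The wrapping.}
We extend $(t_i)_i$ to $i\in\Z$ by setting $t_{i+1}=t_i+r$ for $i\le0$ and for $i\ge M$. We extend these functions $a$-periodically in $y$. The function $s(x,y)=t_{\lfloor x\rfloor+1}(y)$ has linear growth, and it satisfies
\[s(x+1,y)\ge s(x,y)+N+3 .\]
Its convolutions $s_n$ with Gaussians of variance $1/n$ are analytic. They satisfy the same inequality, and they converge to $s$ in measure on bounded sets. Put
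\[W_n(x,y,q)=(g(x,y),\,q+s_n(x,y))\qquad\text{and}\qquad E=W_n\circ k_n .\]
The inequality above shows that $W_n$ is injective on $\{-1\le q\le N+1\}$. This gives $(P_1)$ for $n$ large. By $(S_2)$, for $n$ large we have $\eta L'-r-1\le s_n\le(1-\eta)L'+1$ on the $1/2$-neighborhood of $\Pi$. As $\eta L'>N+10$, this gives $(P_2)$.

Let $Q^\circ$ be the set of points $w=S^lz_i(b)$ with $b\in A$, $i\le m$ and $0\le l<N$. By $(S_4)$, its volume is $maN>1-3\delta-3\delta^2>1-4\delta$. When $n\to\infty$, the map $E$ converges in measure on $Q^\circ$ to the measure-preserving injection
\[E_\infty(w)=S^{l+t_i(b)}(g\times id)(b).\]
By $(S_3)$, we have $\Lambda'\circ E_\infty(w)=T^{l+t_i(b)}\iota'(b)=\Lambda(w)$. The map $\Lambda'$ does not depend on $n$. We extend it by a dummy isolated value outside its domain. Then Fact \ref{inmeasure} gives $\Lambda'\circ E\to\Lambda$ in measure on $Q^\circ$.

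So the part of $\lambda'$ over $E(Q^\circ)$, pulled back by $E$, converges weakly to the part of $\lambda$ over $Q^\circ$. Property $(P_3)$ follows as in Step 6 above.
\end{proof}

\section{Approximation theorems}\label{secapprox}

\subsection{Twist maps: proof of Proposition \ref{twists}}

Let $\epsilon>0$. We partition $D$ into finitely many sets $D_l$ of positive measure whose images by $\beta$ have diameter less than $\epsilon$. We choose compact sets $C_l\subset D_l$ and $C_l'\subset\beta(D_l)$ with $|C_l|<|C'_l|$ and $\sum_l|D_l\setminus C_l|<\epsilon$.

Take a sufficiently fine square grid. Then no square meets two of the $C_l$, nor two of the $C'_l$. Moreover, fewer squares meet $C_l$ than $C'_l$. So there is an injection, defined on a finite set of squares, which sends the squares meeting $C_l$ to squares meeting $C'_l$. A map which realizes this injection by translations is $2\epsilon$-close to $\beta$ on $\bigcup_lC_l$.

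We index the squares by $\Z^2$. Any finite list of distinct points of $\Z^2$ can be sent to the list $(0,1),(0,2),\dots$ by three twists of $\Z^2$. Indeed, for $c$ large, the twist $(i,j)\mapsto(i+cj,j)$ makes the first coordinates distinct. A vertical twist then prescribes the second coordinates, and a horizontal twist prescribes the first ones. Hence our injection is realized by a composition of six twists of $\R^2$ defined by step functions.

It remains to show that such a composition is a limit in measure, on $D$, of compositions of polynomial twists. We argue by induction on the number of factors. Assume that $k_n\to h$ in measure, and let $\sigma$ be one more step twist. By Fact \ref{inmeasure}, $\sigma\circ k_n\to\sigma\circ h$. By the Weierstrass theorem, there is a polynomial twist $\sigma_n$ which is $1/n$-close to $\sigma$ on the bounded set $k_n(D)$, outside a subset of area $1/n$. As $k_n$ preserves the area, $\sigma_n\circ k_n\to\sigma\circ h$ in measure. \qed

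\subsection{Wrapping: proof of Theorem \ref{wrap}}

We use a harmonic oscillator of period $2\pi R$, to which we add a slow drift in the $x$ direction:
\[P_R=p+\frac{q^2+p^2}{2R}+\frac y{2\pi R}=\frac{q^2+(p+R)^2-R^2}{2R}+\frac y{2\pi R}.\]
We define $\Theta_R(x,y,q,p)=(\tilde x,\tilde y,\tilde q,\tilde p)$ by
\begin{align*}
\tilde x&=q\cos2\pi x-(p+R)\sin2\pi x,& \tilde q&=2\pi Rx,\\
\tilde y&=q\sin2\pi x+(p+R)\cos2\pi x,& \tilde p&=P_R .
\end{align*}
This map is real and entire. So is its inverse: one recovers $x$ from $\tilde q$, then $(q,p+R)$ by the opposite rotation, and then $y$ from $\tilde p$.

On $\R^4$, write $p+R+iq=\sqrt{2I}\,e^{i\theta}$. Then $\tilde y+i\tilde x=\sqrt{2I}\,e^{i(\theta-2\pi x)}$ and $dq\wedge dp=d\theta\wedge dI$. Where $I\ne0$, we get
\begin{align*}
d\tilde x\wedge d\tilde y+d\tilde q\wedge d\tilde p&=(d\theta-2\pi\,dx)\wedge dI+2\pi R\,dx\wedge\Big(\frac{dI}R+\frac{dy}{2\pi R}\Big)\\
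&=dq\wedge dp+dx\wedge dy .
\end{align*}
By analytic continuation, $\Theta_R$ is an entire symplectomorphism. Property (a) is clear, since $p\circ\Theta_R=P_R$.

Put $\varrho=\sqrt{R^2-y/\pi}$. Substituting in the formulas for $\Theta_R$, one checks that
\[\Gamma_R(x,y,q)=\Big(x+\frac q{2\pi R},\ y,\ \varrho\sin\frac qR,\ \varrho\cos\frac qR-R\Big).\]
On a compact set we have $\varrho=R+O(1/R)$. This gives (b).

Finally, let $(x,y,q,p)\in K$ be a zero of $P_R$. Then $q^2+(p+R)^2=\varrho^2$ and $p=O(1/R)$. So for $R$ large, this point is equal to $\Gamma_R(x-\frac s{2\pi R},y,s)$, where
\[s=R\arctan\frac q{p+R}=q+O(1/R).\]
When $R\to\infty$, the points $(x-\frac s{2\pi R},y,s,0)$ can accumulate only on $K\cap\{p=0\}$. They therefore all belong to $U\times\{0\}$ for $R$ large. This gives (c). \qed

\subsection{Time changes: proof of Proposition \ref{gauss}}

For $s>0$, the function
\[v_s(\zeta)=\frac1{(\pi s)^2}\int_{\R^4}\exp\Big(-\frac1s\sum_{l=1}^4(\zeta_l-w_l)^2\Big)\,v(w)\,dw\]
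is real entire, and $v_s\to v$ uniformly on $\R^4$ when $s\to0$.

Let $d>0$ be the distance from $K$ to the support of $v$. If $\zeta\in\hat K$, the real ball of center $\mathrm{Re}\,\zeta$ and radius $|\mathrm{Im}\,\zeta|$ is included in $K$. So for $w$ in the support of $v$, we have $|\mathrm{Re}\,\zeta-w|\ge|\mathrm{Im}\,\zeta|+d$, and
\[\mathrm{Re}\sum_l(\zeta_l-w_l)^2=|\mathrm{Re}\,\zeta-w|^2-|\mathrm{Im}\,\zeta|^2\ge d^2 .\]
This quantity remains at least $d^2/2$ for $\zeta$ in a neighborhood of $\hat K$. On this neighborhood, $v_s=O(s^{-2}e^{-d^2/(2s)})$. \qed

\section{Measurable lemmas}\label{secmeas}

\subsection{Lemma for the stacking}

\begin{proof}[Proof of Lemma \ref{stack}]
Here $o(1)$ refers to $M\to\infty$, so that $L'\to\infty$ and $aL'\to1-\delta^2$. Put
\[\ell=\inf_Gr,\qquad\theta=1-2\delta,\qquad m=\lfloor\theta|G|L'\rfloor .\]
By \eqref{marking},
\begin{equation}\label{arith}
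\theta|G|\ell\ge(1-2\delta)(1-\delta-\delta^2)=1-3\delta+\delta^2+2\delta^3 .
\end{equation}
As $ma\ell\to(1-\delta^2)\theta|G|\ell>1-3\delta$, Property $(S_4)$ holds for $M$ large.

\medskip\noindent\emph{The first $m$ blocks.}
The tower $\iota$ fills a set of measure $|G|L$, and an orbit crosses it in time exactly $L$. By the ergodic theorem, almost every orbit meets $\iota(G)$ with frequency $|G|$. So the set $Z$ of points whose orbit meets $\iota(G)$ at least $m$ times during $[0,(\theta+\eta)L']$ has measure $1-o(1)$.

Let $\iota'$ be a tower of height $L'$ which fills a set of measure $1-\delta^2/2$. We call a point $b$ of its base \emph{bad} if the orbit of $\iota'(b)$ meets $\iota(G)$ fewer than $m$ times during $[\eta L',(\theta+3\eta)L']$. Such an orbit avoids $Z$ during $[\eta L',2\eta L']$. Hence the bad points have measure $o(1/L')$. As $aL'\le1-\delta^2$, we can restrict $\iota'$ to a set $A$ of measure $a$ without bad points.

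For $b\in A$, let $t_1(b)<\dots<t_m(b)$ be the first $m$ times $t\ge\eta L'$ at which $T^t\iota'(b)\in\iota(G)$. We define $z_i(b)\in G$ by $(S_3)$. We have
\[t_{i+1}\ge t_i+L>t_i+r\circ z_i\qquad\text{and}\qquad t_m+L\le(\theta+3\eta)L'+L<L'.\]
As $\iota'$ is a tower, the $z_i$ are injective and have disjoint images. For $A_0\subset A$, consider the set
\[\{T^{t_i(b)+t}\iota'(b):\ b\in A_0,\ 0\le t<L\}.\]
Its measure is $L|A_0|$ when computed in the tower $\iota'$, and $L|z_i(A_0)|$ when computed in the tower $\iota$. So $z_i$ preserves the measure. In particular $m\le M$.

\medskip\noindent\emph{The remaining blocks.}
The set $J=D\setminus\bigcup_{i\le m}z_i(A)$ has measure $(M-m)a$. We partition it into sets $J_{m+1},\dots,J_M$ of measure $a$, ordered so that $\sup_{J_i}r\le\inf_{J_{i+1}}r$. For $i>m$, let $z_i:A\to J_i$ be any isomorphism of measure spaces, and put $t_i=t_{i-1}+r\circ z_{i-1}$.

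Only the last inequality of $(S_2)$ remains to be checked. For $m<i<M$, the function $r\circ z_i$ is at most the mean of $r$ on $J_{i+1}$. Therefore
\[\sum_{i>m}r\circ z_i\le\frac1a\int_Jr+\sup r\le\frac{1-\delta}a-m\ell+\sup r .\]
We divide by $L'$, and we use \eqref{arith} together with $\frac{1-\delta}{1-\delta^2}\le1-\delta+\delta^2$. This gives
\[\frac1{L'}\sum_{i>m}r\circ z_i\le2\delta-2\delta^3+o(1).\]
Consequently
\[\frac{t_M+r\circ z_M}{L'}\le\theta+3\eta+2\delta-2\delta^3+o(1)=1-5\eta+o(1),\]
which is less than $1-\eta$ for $M$ large.
\end{proof}

\subsection{Lemma for the limit}

\begin{proof}[Proof of Lemma \ref{limit}]
All the functions below are continuous with values in $[0,1]$. For each $i$, we fix uniformly dense sequences in three spaces: the compactly supported functions on $Y_i\times X$, the compactly supported functions on $Y_i$, and the functions on $X$. At step $j$, we call a function \emph{listed} if it is among the first $j$ terms of one of these sequences with $i\le j$. We put in $\cF_j$:
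\begin{enumerate}[(i)]
\item the elements of $\cF_{j-1}$, and the listed functions of the first kind;
\item a function with compact support in $Y_j\times X$ whose $\lambda_j$-integral is greater than $1-4\delta_j$;
\item for each listed function $f$ on $X$, a function $|f-g|$ such that $\lambda_j(|f-g|)<\delta_j$, where $g$ is compactly supported on $Y_j$;
\item for each listed function $g$ on some $Y_i$, a function $|f-g|$ such that $\lambda_j(|f-g|)<\delta_j$, where $f$ is a function on $X$.
\end{enumerate}
The choices (iii) and (iv) are possible. Indeed, $\lambda_j$-almost everywhere, each of the two coordinates is a Borel function of the other, and continuous functions with compact support are dense in $L^1$.

For $f\in\cF_j$, the sequence $(\lambda_l(f))_{l\ge j}$ converges, and it stays within $\sum_{l\ge j}5\delta_l\le6\delta_j$ of $\lambda_j(f)$. By (i), the measures $\lambda_j$ converge vaguely to a measure $\lambda_\infty$. By (ii), its mass is at least $1-10\delta_j$ for every $j$. So $\lambda_\infty$ is a probability measure, and the convergence is weak. Its second marginal is at most $\mu$, and hence is equal to $\mu$.

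The functions chosen in (iii) and (iv) at step $j$ have $\lambda_\infty$-integral at most $7\delta_j$. So in $L^1(\lambda_\infty)$, the closed subspace of functions of the first coordinate is equal to the closed subspace of functions of the second one. The two coordinates thus generate the same $\sigma$-algebra modulo $\lambda_\infty$. This means that $\lambda_\infty$ is carried by the graph of an isomorphism between its marginals.
\end{proof}

\begin{thebibliography}{DHKW26}

\bibitem[AK42]{AK42}
W.~Ambrose and S.~Kakutani.
Structure and continuity of measurable flows.
{\em Duke Math. J.}, 9:25--42, 1942.

\bibitem[AK70]{AK70}
D.~Anosov and A.~Katok.
New examples in smooth ergodic theory. Ergodic diffeomorphisms.
{\em Trans. Moscow Math. Soc.}, 23:1--35, 1970.

\bibitem[Anz51]{Anz51}
H.~Anzai.
On an example of a measure preserving transformation which is not conjugate to its inverse.
{\em Proc. Japan Acad.}, 27:517--522, 1951.

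\bibitem[AOW85]{AOW85}
P.~Arnoux, D.~Ornstein, and B.~Weiss.
Cutting and stacking, interval exchanges and geometric models.
{\em Israel J. Math.}, 50:160--168, 1985.

\bibitem[Ber22]{Ber22}
P.~Berger.
Analytic pseudo-rotations.
arXiv:2210.03438, 2022.

\bibitem[Ber24]{Ber24}
P.~Berger.
Analytic pseudo-rotations II: a principle for spheres, disks and annuli.
Preprint, 2024.

\bibitem[BG03]{BG03}
Y.~Brenier and W.~Gangbo.
$L^p$ approximation of maps by diffeomorphisms.
{\em Calc. Var. Partial Differential Equations}, 16:147--164, 2003.

\bibitem[BK19]{BK19}
S.~Banerjee and P.~Kunde.
Real-analytic AbC constructions on the torus.
{\em Ergodic Theory Dynam. Systems}, 39:2643--2688, 2019.

\bibitem[BR77]{BR77}
R.~Burton and A.~Rothstein.
Isomorphism theorems in ergodic theory.
Technical report, Oregon State University, 1977.

\bibitem[Bro61]{Bro61}
M.~Brown.
The monotone union of open $n$-cells is an open $n$-cell.
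{\em Proc. Amer. Math. Soc.}, 12:812--814, 1961.

\bibitem[Del26]{Del26}
Y.~Delaporte.
Analytic symplectomorphisms displaying minimal ergodicity on the sphere, cylinder and disk.
arXiv:2603.06053, 2026.

\bibitem[DHKW26]{DHKW26}
F.~Deng, G.~Huang, F.~Kutzschebauch, and E.~F. Wold.
Holomorphic approximation for real diffeomorphism groups.
arXiv:2608.12565, 2026.

\bibitem[FK04]{FK04}
B.~Fayad and A.~Katok.
Constructions in elliptic dynamics.
{\em Ergodic Theory Dynam. Systems}, 24:1477--1520, 2004.

\bibitem[FW22]{FW22}
M.~Foreman and B.~Weiss.
Measure preserving diffeomorphisms of the torus are unclassifiable.
{\em J. Eur. Math. Soc.}, 24:2605--2690, 2022.

\bibitem[Gra58]{Gra58}
H.~Grauert.
On Levi's problem and the imbedding of real-analytic manifolds.
{\em Ann. of Math.}, 68:460--472, 1958.

\bibitem[Kat73]{Kat73}
A.~Katok.
Ergodic perturbations of degenerate integrable Hamiltonian systems.
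{\em Math. USSR Izv.}, 7:535--571, 1973.

\bibitem[Kus65]{Kus65}
A.~Kushnirenko.
An upper bound for the entropy of a classical dynamical system.
{\em Dokl. Akad. Nauk SSSR}, 161:37--38, 1965.

\bibitem[Lin75]{Lin75}
D.~Lind.
Locally compact measure preserving flows.
{\em Adv. Math.}, 15:175--193, 1975.

\bibitem[LM95]{LM95}
F.~Lalonde and D.~McDuff.
The geometry of symplectic energy.
{\em Ann. of Math.}, 141:349--371, 1995.

\bibitem[LT77]{LT77}
D.~Lind and J.-P. Thouvenot.
Measure-preserving homeomorphisms of the torus represent all finite entropy ergodic transformations.
{\em Math. Systems Theory}, 11:275--282, 1977.

\bibitem[Mun60]{Mun60}
J.~Munkres.
Obstructions to the smoothing of piecewise-differentiable homeomorphisms.
{\em Ann. of Math.}, 72:521--554, 1960.

\bibitem[Var63]{Var63}
V.~S. Varadarajan.
Groups of automorphisms of Borel spaces.
{\em Trans. Amer. Math. Soc.}, 109:191--220, 1963.

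\bibitem[vN32]{vN32}
J.~von Neumann.
Zur Operatorenmethode in der klassischen Mechanik.
{\em Ann. of Math.}, 33:587--642, 1932.

\end{thebibliography}
\end{document}
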